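\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\LO}{LO}

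\begin{document}

\title[Lowest occurrence for torsion classes]{Lowest occurrence for torsion classes on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Eichler--Shimura relation with multiplicity for Shimura varieties uniformised by the complex $n$-ball. On cohomology of degree $k\le n$ with arbitrary finite coefficients, the Hecke polynomial is divisible by $\prod_{j=0}^{n-k}(z-p^j\Fr)$. We deduce that, for $k\le n/2$ and every prime $\ell$, the Galois composition factors of the mod $\ell$ cohomology are characters, and that the Hecke eigensystems have the Satake parameters of theta lifts from a unitary group in $k$ variables.
\end{abstract}
\maketitle

\section*{Introduction}

A pole of an Eisenstein series and an early occurrence in a tower of theta lifts both reflect one feature of an automorphic representation, namely a factor $(\chi,b)$ of its Arthur parameter. Following M{\oe}glin \cite{Mo} and Ginzburg--Jiang--Soudry \cite{GJS}, Wu \cite{Wu} showed for unitary groups that the largest positive pole of the Eisenstein series attached to $\chi\otimes\sigma$ determines the lowest occurrence of $\sigma$. Jiang's $(\tau,b)$-theory \cite{Ji} places such results in a general framework.

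One of the main uses of these ideas is geometric. Let $X$ be a unitary Shimura variety whose components are quotients of the $n$-ball, and put $N=n+1$. By the endoscopic classification, a complex Hecke eigenclass of degree $k\le n$ has a factor $(\tau,b)$ with $b\ge N-k$. If $k\le n/2$, there is only room for $\tau$ to be a character. Bergeron, Millson and M{\oe}glin \cite{BMM} passed from this factor to a pole, and from the pole to a theta lift, in their work on the Hodge conjecture. The Galois action in these degrees is then potentially abelian. For $k=1$ this goes back to Murty and Ramakrishnan \cite{MR}.

This paper asks what remains of this picture for cohomology with finite coefficients, where there is no $L$-function, no residue and no trace formula. Much is known about \emph{vanishing}: an eigensystem that is generic at one prime occurs only in the middle degree. See \cite{EG,Bo,CS,Ko2}, and \cite{HL,Zou} for more general groups and parameters. For the compact varieties of Harris--Taylor type, Boyer \cite{Bo} and Koshikawa \cite{Ko1} bound the distance from the middle degree by the length of the longest progression $\alpha,p\alpha,p^2\alpha,\dots$ among the Satake parameters at a split prime. These statements treat each prime separately and concern eigenvalues modulo $\ell$. We show that the progression begins with the Frobenius operator itself, and that this is an exact identity for all coefficients. The progressions at different primes are thereby tied together.

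To state the result, let $L$ be the Galois closure of the CM field defining $X$. For almost every place $v$ of $L$ of degree one, lying over a prime $p$, there is a Hecke polynomial $H_v(z)$ of degree $N$ and a geometric Frobenius element $\Fr_v$. Let $\eps$ be the mod $\ell$ character of $G_L=\mathrm{Gal}(\overline L/L)$ with $\eps(\Fr_v)=p$. We say that a mod $\ell$ eigensystem $\lambda$ has \emph{lowest occurrence at most $k$} with respect to a character $\chi$ of $G_L$ if, for almost all such $v$,
\[
\prod_{j=0}^{N-k-1}\bigl(z-p^j\chi(\Fr_v)\bigr)\quad\text{divides}\quad\lambda(H_v)(z).
\]
This is the shape of the Hecke polynomial of a theta lift from a unitary group in $k$ variables. The precise definitions are in Sec.~\ref{sec:notation}.

\begin{thm}[{Thms.~\ref{thm:relation}, \ref{thm:abelian} and Cor.~\ref{cor:string}}]\label{thm:main}
Let $n\ge2$ and $0\le k\le n$. The variety $X$ may be compact or not, and its level is arbitrary.
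\begin{enumerate}
\item For almost all $v$ of degree one and all $m$ prime to $p$, the polynomial $H_v(z)$ acting on $H^k(X,\ZZ/m)$ is divisible by
\[
(z-\Fr_v)(z-p\Fr_v)\cdots(z-p^{n-k}\Fr_v).
\]
\item Let $k\le n/2$ and let $\ell$ be any prime. Every composition factor of the $G_L$-module $H^k(X,\Fl)$ is a character. If the character $\chi$ occurs in the generalised eigenspace of $\lambda$, then $\lambda$ has lowest occurrence at most $k$ with respect to $\chi$.
\item In the situation of (2), suppose that $\ell$ exceeds a bound depending only on $N$ and $[L:\QQ]$. Then a Galois representation attached to $\lambda$ contains all but at most $\lfloor k/2\rfloor$ of the characters $\chi,\chi\eps,\dots,\chi\eps^{n-k}$.
\end{enumerate}
\end{thm}

For $k=n$, part (1) is the usual congruence relation \cite{We}. The range in part (2) is the same as in characteristic zero. Because part (1) holds exactly, and not merely up to nilpotents, it also gives a reciprocity law: under a condition at a single prime, $G_L$ acts on integral cohomology through a character with values in the Hecke algebra (Thm.~\ref{thm:reciprocity}). For $k>n/2$ we obtain an approximation to a factor $(\tau,b)$ (Thm.~\ref{thm:tau-b}).

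The proof of part (1) takes place in characteristic $p$. The special fibre carries a one-dimensional $p$-divisible group of height $N$. We restrict cohomology to the $k$-dimensional locus where its connected part has height at least $N-k$, and a weak Lefschetz argument shows that nothing is lost. The use of these strata, and of their affineness, is due to Harris--Taylor \cite{HT}, Ito \cite{It} and Boyer \cite{Bo}. We then compute the Hecke correspondences on this locus, in the way that Eichler and Shimura did on the ordinary locus. The multiplicities are Gaussian binomial coefficients, and the $q$-binomial theorem factors the Hecke polynomial.

The theorem falls short of a full analogue of \cite{BMM,Wu} in two respects. Our notion of lowest occurrence is defined by Satake parameters, and we do not construct a form on the smaller unitary group whose global theta lift is the given class. Also, for $k\ge2$ we do not know that \emph{all} the characters in part (3) occur. Remark~\ref{rmk:limit} explains the obstruction.

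The article is organised as follows. Sec.~\ref{sec:notation} introduces the varieties and their Hecke polynomials, and Sec.~\ref{sec:known} records two known results. The main results are stated and proved in Sec.~\ref{sec:main}, granting two geometric inputs. The first, the computation of the Hecke correspondences on a stratum, is carried out in Sec.~\ref{sec:computation}. The second, the injectivity of restriction to the stratum, is proved in Sec.~\ref{sec:injectivity}.

\section{Notation and Preliminary}\label{sec:notation}

Let $E$ be a CM field with maximal totally real subfield $F$, and let $L\subset\mathbb{C}$ be its Galois closure over $\QQ$. Fix $n\ge2$ and put $N=n+1$. We fix a PEL datum in the sense of \cite[\S5]{Kot} whose algebra $B$ is central simple of dimension $\delta^2$ over $E$. Let $G$ be its group of similitudes. We assume that the group of real isometries is
\[
U(n,1)\times U(N)^{[F:\QQ]-1}.
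\]
The case $B=E$ is that of a Hermitian space of dimension $N$. We allow the isometry group to be isotropic over $\QQ$.

\subsection{Shimura varieties}\label{sec:models}

Fix a neat compact open subgroup $K$ of $G(\mathbb{A}_f)$. Let $X$ be the moduli space over $L$ of abelian varieties $A$ with polarisation, endomorphisms and level $K$ structure of the given type. It is a finite union of copies of the Shimura variety of $G$, and is smooth of dimension $n$. We write $H^k(X,\Lambda)$ for the \'etale cohomology of $X_{\overline L}$.

The Lie algebra of $A$ is a direct sum of parts $\Lie_\sigma A$ indexed by the embeddings $\sigma:E\to L$. The signature condition gives a CM type $\Sigma$ and an element $\sigma_0\in\Sigma$ such that $\Lie_{\sigma_0}A$ has rank $\delta$ and $\Lie_\sigma A=0$ for the other $\sigma\in\Sigma$. Put $\cL=\det(\Lie_{\sigma_0}A)^{-1}$. By the Kodaira--Spencer isomorphism, some positive powers of $\cL$ and of the canonical bundle are isomorphic as automorphic line bundles. Hence a positive power of $\cL$ extends to an ample line bundle on the Baily--Borel compactification of $X$. That compactification is normal, and its boundary is finite.

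By \cite{Kot,La}, resolution of singularities over $L$ and spreading out, we can choose an integer $M$ with the following properties.
\begin{itemize}
\item[(M1)] The datum and the level are unramified away from $M$, and the moduli problem is represented by a smooth scheme $\cX$ over $\mathcal O_L[1/M]$.
\item[(M2)] The scheme $\cX$ is open and fibrewise dense in a projective $\mathcal O_L[1/M]$-scheme $\cX^*$ with geometrically normal fibres. The complement is finite over the base, and a positive power of $\cL$ extends to a relatively ample line bundle on $\cX^*$.
\item[(M3)] The scheme $\cX$ is the complement of a relative strict normal crossings divisor in a smooth projective $\mathcal O_L[1/M]$-scheme.
\end{itemize}

Call a finite place $v$ of $L$ \emph{good} if it has degree one and its residue characteristic $p$ does not divide $M$. Then $p$ splits completely in $L$. The good places have density one. By Chebotarev's theorem, every element of a finite quotient of $G_L$ is therefore conjugate to the geometric Frobenius $\Fr_v$ for infinitely many good $v$. The letter $p$ always denotes the prime below $v$.

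\subsection{Hecke polynomials}\label{sec:hecke}

Let $v$ be good. It identifies the embeddings $\sigma:E\to L$ with the places of $E$ above $p$. Over $\mathcal O_{L,v}=\ZZ_p$ we get a decomposition
\[
A[p^\infty]=A_\Sigma\oplus A_{\overline\Sigma},\qquad A_\Sigma=\bigoplus_{\sigma\in\Sigma}A_\sigma ,
\]
and the polarisation identifies $A_{\overline\Sigma}$ with the dual of $A_\Sigma$. The group $A_\sigma$ is \'etale for $\sigma\in\Sigma\setminus\{\sigma_0\}$. By Morita equivalence $A_{\sigma_0}=\cG^{\delta}$, where $\cG$ is a $p$-divisible group of dimension $1$ and height $N$.

Let $x$ be a point of $\cX$ with values in a $\ZZ_p$-scheme, and let $C\subset\cG_x$ be a finite locally free subgroup of order $p^i$. Let $C^\perp\subset A_{\overline\Sigma}[p^i]$ be the annihilator of $C^\delta\subset A_\Sigma[p^i]$. We write $x/C$ for the point given by $A/(C^\delta\oplus C^\perp)$. It carries the induced endomorphisms and level structure, and the polarisation whose pull-back is $p^i$ times the given one. An isogeny that multiplies the polarisation by a prescribed scalar is determined on $A_{\overline\Sigma}$ by its effect on $A_\Sigma$. This gives
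\begin{equation}\label{eq:transitive}
(x/C)/(C'/C)=x/C'\qquad\text{for }C\subset C'.
\end{equation}
For the same reason, in characteristic $p$ we have
\begin{equation}\label{eq:frobenius}
x/\cG_x[\mathrm F]=\Phi(x).
\end{equation}
Here $\cG_x[\mathrm F^j]$ is the kernel of the $j$-th power of the relative Frobenius, and $\Phi$ is the Frobenius endomorphism of the $\FF_p$-scheme $\cX\otimes\FF_p$.

For $0\le i\le N$, let $Y_i$ be the finite \'etale cover of $X$ classifying pairs $(x,C)$ with $C\subset\cG_x[p]$ of order $p^i$. Put $s(x,C)=x$ and $t(x,C)=x/C$, and let $T_{v,i}=s_*t^*$ act on cohomology. These are spherical Hecke operators of $G(\QQ_p)$, defined over $L$. As $v$ and $i$ vary, they commute with each other and with $G_L$. The Hecke polynomial is
\[
H_v(z)=\sum_{i=0}^N(-1)^ip^{i(i-1)/2}\,T_{v,i}\,z^{N-i}.
\]
On an eigenclass its roots are, up to a common scalar, the Satake parameters of the factor $\GL_N(\QQ_p)$ of $G(\QQ_p)$ indexed by $\sigma_0$. We also put
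\begin{equation}\label{eq:q-binomial}
P_{v,b}(z,f)=\prod_{j=0}^{b-1}(z-p^jf)=\sum_{j=0}^b(-1)^jp^{j(j-1)/2}\qb bj f^jz^{b-j}.
\end{equation}
The second equality is the $q$-binomial theorem, and $\qb bj$ is the number of $j$-dimensional subspaces of $\FF_p^b$.

\subsection{Eigensystems and lowest occurrence}

Fix a prime $\ell$. Let $\eps:G_L\to\FF_\ell^\times$ be the inverse of the mod $\ell$ cyclotomic character, so that $\eps(\Fr_v)=p$ for good $v\nmid\ell$. Its order is at least $(\ell-1)/[L:\QQ]$.

Let $\TT$ be the polynomial ring over $\ZZ_\ell$ on the symbols $T_{v,i}$, for good $v\nmid\ell$ and $1\le i\le N$. An \emph{eigensystem} is a homomorphism $\lambda:\TT\to\Fl$. We write $H^k(X,\Fl)_\lambda$ for its generalised eigenspace. A continuous semisimple representation $\rho:G_L\to\GL_N(\Fl)$ is \emph{attached} to $\lambda$ if $\rho(\Fr_v)$ has characteristic polynomial $\lambda(H_v)$ for almost all good $v$. Such representations are constructed, under hypotheses on the datum, in \cite{Sc,CS}. They appear below only in Thm.~\ref{thm:tau-b} and Cor.~\ref{cor:string}, where they are part of the data.

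At a split place, the unramified theta lift from $\GL_k$ to $\GL_N$ adjoins to the Satake parameters a geometric progression of ratio $p$ and length $N-k$ \cite{Mi}. The splitting character fixes its first term. For a character $\chi:G_L\to\Fl^\times$ we therefore define
\[
\LO_\chi(\lambda)=\min\bigl\{k:\ P_{v,N-k}(z,\chi(\Fr_v))\text{ divides }\lambda(H_v)(z)\text{ for almost all good }v\bigr\},
\]
where $k$ ranges over $0,\dots,N$.

\section{Some relevant results on Newton strata and finite groups}\label{sec:known}

Let $v$ be good and let $\overline X=\cX\otimes\Fp$ be the geometric special fibre at $v$. We write $\Phi$ also for the $\Fp$-linear Frobenius endomorphism of $\overline X$. For $1\le h\le N$, let $Z_h\subset\overline X$ be the reduced closed subscheme where the connected part of $\cG$ has height at least $h$. Thus $Z_1=\overline X$. Put $Z_{N+1}=\emptyset$ and $Z_h^\circ=Z_h\setminus Z_{h+1}$. Let $\omega$ be the dual of $\Lie\cG$, so that $\omega^{\delta}\cong\cL$ on $\overline X$.

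\begin{prop}[{\cite[II.1, III.4]{HT}, \cite{It}}]\label{prop:strata}
\leavevmode
\begin{enumerate}
\item $Z_{h+1}$ is the zero locus of a section $a_h$ of $\omega^{p^h-1}$ over $Z_h$.
\item $Z_h$ is smooth of pure dimension $N-h$, or empty. In particular $Z_h^\circ$ is dense in $Z_h$.
\end{enumerate}
\end{prop}

The references impose global hypotheses on the datum, but the argument is local, and we recall it. On $Z_h$, multiplication by $p$ on the formal group of $\cG$ is $y\mapsto a_hy^{p^h}+\cdots$ in a local coordinate $y$. This gives (1). By the Serre--Tate theorem, deforming a point $x$ is the same as deforming $\cG_x$. The deformation space of $\cG_x$ is formally smooth over that of its connected part \cite[\S4]{Dr}. On the latter, the height is at least $h$ exactly where the first $h-1$ Lubin--Tate coordinates vanish. This gives (2).

\begin{thm}[{\cite[Thm.~0.2]{LP}}]\label{thm:LP}
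For every $r$ there is a constant $J(r)$, independent of $\ell$, with the following property. Every finite subgroup $\Gamma$ of $\GL_r(\Fl)$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ such that
\begin{enumerate}
\item $[\Gamma:\Gamma_1]\le J(r)$;
\item $\Gamma_1/\Gamma_2$ is a possibly empty product of finite simple groups of Lie type;
\item $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$;
\item $\Gamma_3$ is an $\ell$-group.
\end{enumerate}
\end{thm}

We will often use the fact that a normal $\ell$-subgroup of a finite group acts trivially on every semisimple representation over $\Fl$. Indeed, its fixed vectors in an irreducible representation form a non-zero subrepresentation.

\section{Congruence Relations and Main Results}\label{sec:main}

Throughout this section $0\le k\le n$ and $b=N-k$.

\begin{thm}\label{thm:relation}
Let $v$ be good and let $\Lambda=\ZZ/m$ with $p\nmid m$. Let $R$ be the commutative subring of $\End H^k(X,\Lambda)$ generated by $\Fr_v$ and the $T_{v,i}$. Then $P_{v,b}(z,\Fr_v)$ divides $H_v(z)$ in $R[z]$.
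\end{thm}

\begin{proof}
Let $f,t_0,\dots,t_N$ be indeterminates. Divide $\sum_i(-1)^ip^{i(i-1)/2}t_iz^{N-i}$ by the monic polynomial $P_{v,b}(z,f)$. The remainder depends linearly on the dividend, so each of its coefficients has the form $\sum_{i,j}c_{ij}t_if^j$ with $c_{ij}\in\ZZ$. Fix one coefficient. We must show that
\begin{equation}\label{eq:remainder}
\sum_{i,j}c_{ij}\,T_{v,i}\Fr_v^j=0\quad\text{on }H^k(X,\Lambda).
\end{equation}

By Lemma~\ref{lem:specialise} and Prop.~\ref{prop:injective}, there is an injection
\[
H^k(X,\Lambda)\hookrightarrow H^k(Z_b,\Lambda).
\]
It carries $\Fr_v$ to $\Phi^*$, and $T_{v,i}$ to the action of a weighted correspondence $\mathsf T_i$ on $Z_b$ (see Sec.~\ref{sec:weighted}). So the left side of \eqref{eq:remainder} is induced by the weighted correspondence $\mathsf c=\sum c_{ij}\Phi^j\mathsf T_i$.

Consider the action of $\mathsf c$ on the free abelian group on $Z_b^\circ(\Fp)$. By Prop.~\ref{prop:factor}, the polynomial $\sum_i(-1)^ip^{i(i-1)/2}\mathsf T_iz^{N-i}$ is a multiple of $P_{v,b}(z,\Phi)$ over a ring of endomorphisms of this group in which $\Phi$ is central. Division by a monic central polynomial has a unique remainder. Hence $\mathsf c$ kills every point of $Z_b^\circ(\Fp)$. As $Z_b^\circ$ is dense in $Z_b$, Lemma~\ref{lem:generic} shows that $\mathsf c$ acts as zero on $H^k(Z_b,\Lambda)$. This proves \eqref{eq:remainder}.
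\end{proof}

\begin{cor}\label{cor:eigenvalue}
Let $v\nmid\ell$ be good and let $\alpha$ be an eigenvalue of $\Fr_v$ on $H^k(X,\Fl)_\lambda$. Then $P_{v,b}(z,\alpha)$ divides $\lambda(H_v)(z)$.
\end{cor}

\begin{proof}
Since $\TT$ commutes with $\Fr_v$, there is a non-zero vector on which $\TT$ acts by $\lambda$ and $\Fr_v$ by $\alpha$. It defines a homomorphism $R\to\Fl$, where $R$ is the ring of Thm.~\ref{thm:relation} for $m=\ell$. Apply this homomorphism to the factorisation of $H_v$.
\end{proof}

We now let $v$ vary.

\begin{thm}\label{thm:abelian}
Let $k\le n/2$ and let $\ell$ be any prime. Every composition factor of the $G_L$-module $H^k(X,\Fl)_\lambda$ is a character $\chi$, and $\LO_\chi(\lambda)\le k$. Any two of these characters agree on $\ker\eps$.
\end{thm}

\begin{proof}
Note that $2b>N$. Let $g\in\ker\eps$. Choose a good $v\nmid\ell$ such that $p\equiv1\pmod\ell$ and $\Fr_v$ acts on $H^k(X,\Fl)$ as a conjugate of $g$. By Cor.~\ref{cor:eigenvalue}, every eigenvalue of $g$ on $H^k(X,\Fl)_\lambda$ is a root of $\lambda(H_v)$ of multiplicity at least $b$. This polynomial has degree $N<2b$. Therefore
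\begin{equation}\label{eq:single}
\text{each }g\in\ker\eps\text{ has at most one eigenvalue on }H^k(X,\Fl)_\lambda .
\end{equation}

Let $\tau$ be a composition factor. Put $D=\tau(\ker\eps)$, and let $D_0$ be the subgroup of scalars in $D$, which has order prime to $\ell$. By \eqref{eq:single}, every element of $D$ is a scalar times a unipotent matrix. So $D/D_0$ is an $\ell$-group, and $D=D_0\times U$ with $U$ the unique Sylow $\ell$-subgroup of $D$. Then $U$ is normal in $\tau(G_L)$, hence trivial. Thus $\ker\eps$ acts by scalars. Since $G_L/\ker\eps$ is cyclic, $\tau(G_L)$ is abelian and $\tau$ is a character.

The inequality $\LO_\tau(\lambda)\le k$ is now Cor.~\ref{cor:eigenvalue}, and the last assertion is \eqref{eq:single}.
\end{proof}

\begin{rmk}
The group $H^{k+1}(X,\ZZ_\ell)[\ell]$ is a quotient of $H^k(X,\FF_\ell)$. So the theorem describes the torsion of integral cohomology up to degree $n/2+1$.
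\end{rmk}

Composition factors do not see nilpotents. The next result uses the exactness of Thm.~\ref{thm:relation}.

\begin{thm}\label{thm:reciprocity}
Let $k\le n/2$, and assume that $\eps$ has order at least $b$. Let $\lambda$ be an eigensystem occurring in $H^k(X,\Fl)$, with kernel $\fm$. Suppose that there is one good place $v_0\nmid\ell$ such that $\eps(\Fr_{v_0})$ generates $\eps(G_L)$ and $P_{v_0,b}(z,\alpha)$ divides $\lambda(H_{v_0})$ for only one $\alpha$.

Let $\Lambda$ be $\ZZ/\ell^m$ or $\ZZ_\ell$, put $H=H^k(X,\Lambda)_\fm$, and let $\TT_H$ be the image of $\TT$ in $\End H$. Then $G_L$ acts on $H$ through a character $\widetilde\chi:G_L\to\TT_H^\times$. For every good $v\nmid\ell$, the polynomial $P_{v,b}(z,\widetilde\chi(\Fr_v))$ divides $H_v(z)$ in $\TT_H[z]$.
\end{thm}

\begin{proof}
The characters occurring in $H^k(X,\Fl)_\lambda$ agree on $\ker\eps$ by Thm.~\ref{thm:abelian}. They agree at $\Fr_{v_0}$ by Cor.~\ref{cor:eigenvalue} and the hypothesis. So there is only one, say $\chi$.

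First let $\Lambda=\ZZ/\ell^m$. We may assume $H\ne0$, so that $\TT_H$ is a finite local ring. Let $v\nmid\ell$ be any good place such that $p$ generates $\eps(G_L)$. Put
\[
R=\TT_H[\Fr_v]\subset\End H,\qquad \overline R=R\otimes_{\TT_H,\lambda}\Fl .
\]
We claim that $R=\TT_H$. By Nakayama's lemma it is enough to show that $\dim\overline R=1$.

Each maximal ideal of $R$ is the annihilator of a composition factor of the faithful $R$-module $H$. By induction on $m$, such a factor also occurs in the $\TT[\Fr_v]$-module $H^k(X,\FF_\ell)$. Hence every $\Fl$-algebra homomorphism $\overline R\to\Fl$ sends $\Fr_v$ to an eigenvalue on $H^k(X,\Fl)_\lambda$, that is, to $\alpha=\chi(\Fr_v)$. As $\overline R$ is generated by $\Fr_v$, it is local.

If $\dim\overline R>1$, there is a homomorphism $\overline R\to\Fl[u]/(u^2)$ sending $\Fr_v$ to $\alpha+u$. By Thm.~\ref{thm:relation}, the polynomial $\lambda(H_v)\in\Fl[z]$ then vanishes at $p^j(\alpha+u)$ for $0\le j<b$. So each $p^j\alpha$ is a multiple root. These $b$ roots are distinct, which gives $2b\le N$, a contradiction. This proves the claim.

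By Chebotarev's theorem, every $g\in G_L$ such that $\eps(g)$ generates $\eps(G_L)$ acts on $H$ by an element of $\TT_H$. Such elements generate $G_L$, and we obtain $\widetilde\chi$. The divisibility is Thm.~\ref{thm:relation}.

If $\Lambda=\ZZ_\ell$, then $H/\ell^mH$ embeds in $H^k(X,\ZZ/\ell^m)_\fm$. So each $g$ acts on $H/\ell^mH$ as an element of $\TT_H$, for every $m$. Since $\TT_H$ is closed in $\End H$, both assertions pass to the limit.
\end{proof}

Finally we translate the relation into a statement about Galois representations. Here all degrees $k\le n$ are allowed. Put
\[
c(N)=J(N+1)\,(N+1)!\,N^{N^2+1}.
\]

\begin{thm}\label{thm:tau-b}
Assume that $\eps$ has order at least $c(N)$. Let $\tau$ be a composition factor of $H^k(X,\Fl)_\lambda$, and let $\rho$ be attached to $\lambda$. Then
\[
\rho\cong\rho'\oplus\bigoplus_{j=0}^{b-1}\rho_j\otimes\eps^j,
\]
where, for all $j$ and all $g\in G_L$, every eigenvalue of $\tau(g)$ is an eigenvalue of $\rho_j(g)$. In particular $\rho$ has at least $b$ irreducible constituents, and each $\tau(g)$ has at most $N/b$ distinct eigenvalues.
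\end{thm}

\begin{proof}
By Cor.~\ref{cor:eigenvalue} and Chebotarev's theorem,
\begin{equation}\label{eq:pointwise}
\prod_{j=0}^{b-1}\bigl(z-\alpha\,\eps(g)^j\bigr)\quad\text{divides}\quad\det(z-\rho(g))
\end{equation}
for every $g\in G_L$ and every eigenvalue $\alpha$ of $\tau(g)$. Thus $\tau(\ker\rho)$ consists of unipotent elements. It is a normal $\ell$-subgroup of $\tau(G_L)$, so it is trivial. Hence $\tau$ factors through the image $\Gamma\subset\GL_{N+1}(\Fl)$ of $\rho\oplus\eps$.

We first find a central element of $\Gamma$ on which $\eps$ has large order. Apply Thm.~\ref{thm:LP}. The group $\Gamma_3$ is trivial, because $\rho\oplus\eps$ is semisimple. The group $\Gamma_1/\Gamma_2$ is perfect, so $\eps(\Gamma_2)=\eps(\Gamma_1)$. Hence there is $x\in\Gamma_2$ such that $\eps(x)$ has order at least $c(N)/J(N+1)$. The group $\Gamma_2$ is diagonalisable, and $\Gamma$ permutes the at most $N+1$ characters through which it acts. An element fixing all these characters centralises $\Gamma_2$. So $x$ has at most $(N+1)!$ conjugates, and they commute. Their product $y$ is central in $\Gamma$, and $\eps(y)$ has order at least $N^{N^2+1}$.

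By Schur's lemma, $y$ acts by a scalar on $\tau$ and on each irreducible constituent $\pi$ of $\rho$. Consider the roots of unity
\[
\zeta_{\pi,j}=\pi(y)\,\tau(y)^{-1}\eps(y)^{-j},\qquad 0\le j<b.
\]
There are at most $N^2$ of them. If one has order $d$ with $2\le d\le N$, replace $y$ by $y^d$. Each such step increases the number of $\zeta_{\pi,j}$ equal to $1$, so there are at most $N^2$ steps. At the end, each $\zeta_{\pi,j}$ is either $1$ or of order greater than $N$, and $\eps(y)$ still has order at least $N$. In particular, for a given $\pi$ there is at most one $j$ with $\zeta_{\pi,j}=1$. Define $\rho_j\otimes\eps^j$ to be the sum of the constituents $\pi$ with $\zeta_{\pi,j}=1$, and $\rho'$ to be the sum of the remaining ones.

Fix $j$, an element $g\in\Gamma$ and an eigenvalue $\alpha$ of $\tau(g)$. Apply \eqref{eq:pointwise} to $gy^u$ for $u=0,\dots,N$. For each $u$ we get a constituent $\pi$ and an eigenvalue $\beta$ of $\pi(g)$ with
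\[
\alpha\,\eps(g)^j=\beta\,\zeta_{\pi,j}^{\,u}.
\]
There are at most $N$ pairs $(\pi,\beta)$, so one pair occurs for two values of $u$. For this pair $\zeta_{\pi,j}$ has order at most $N$, and is therefore $1$. Thus $\pi$ occurs in $\rho_j\otimes\eps^j$ and $\beta=\alpha\,\eps(g)^j$. This says that $\alpha$ is an eigenvalue of $\rho_j(g)$.

The last assertions follow because every $\rho_j$ is non-zero and one of them has dimension at most $N/b$.
\end{proof}

\begin{cor}\label{cor:string}
Let $k\le n/2$, let $\chi$ be a character occurring in $H^k(X,\Fl)_\lambda$, and let $\rho$ be attached to $\lambda$.
\begin{enumerate}
\item If $\eps$ has order at least $c(N)$, then $\rho$ contains $\chi\eps^j$ for all but at most $\lfloor k/2\rfloor$ of the indices $0\le j<b$.
\item If $k=1$, then for every $\ell$ we have $\rho\cong\chi\oplus\chi\eps\oplus\dots\oplus\chi\eps^{n-1}\oplus\chi'$ for some character $\chi'$.
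\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Thm.~\ref{thm:tau-b} with $\tau=\chi$. If $\dim\rho_j=1$, then $\rho_j=\chi$. If $\dim\rho_j=2$, then $\rho_j$ has the same characteristic polynomials as $\chi\oplus\chi^{-1}\det\rho_j$, and contains $\chi$ by the Brauer--Nesbitt theorem. So if $e$ of the characters $\chi\eps^j$ are missing from $\rho$, then $e$ of the $\rho_j$ have dimension at least $3$. This gives $b+2e\le N=b+k$.

For (2), note that \eqref{eq:pointwise} holds for every $\ell$. Put $\chi'=\det\rho\cdot\prod_{j<n}(\chi\eps^j)^{-1}$. The two sides of the asserted isomorphism then have the same characteristic polynomials, and Brauer--Nesbitt applies again.
\end{proof}

\begin{rmk}\label{rmk:limit}
Let $r$ be a two-dimensional representation whose adjoint $\mathrm{Ad}^0r$ is irreducible. Every element has the eigenvalue $1$ on $\mathrm{Ad}^0r$. So $1\oplus(\eps\otimes\mathrm{Ad}^0r)\oplus\eps^2$ satisfies \eqref{eq:pointwise} with $\tau=1$, $N=5$ and $k=2$, although it does not contain $\eps$. The loss in Cor.~\ref{cor:string}(1) therefore cannot be removed by using \eqref{eq:pointwise} alone.
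\end{rmk}

\section{Computation of Hecke Correspondences on a Stratum}\label{sec:computation}

In the last two sections $v$ is a fixed good place and $\Lambda=\ZZ/m$ with $p\nmid m$.

\subsection{Weighted correspondences}\label{sec:weighted}

We use a simple form of the weightings of \cite[XVII.6.2]{SGA4}. A \emph{weighted correspondence} on a scheme $S$ consists of two morphisms $s,t:Y\to S$ with $s$ finite, together with a morphism of \'etale sheaves $\theta:s_*\ZZ\to\ZZ$. Since $s_*$ is exact and $s_*\Lambda=s_*\ZZ\otimes\Lambda$, it acts on cohomology by
\[
H^k(S,\Lambda)\xrightarrow{t^*}H^k(Y,\Lambda)=H^k(S,s_*\Lambda)\xrightarrow{\ \theta\ }H^k(S,\Lambda).
\]
The stalk of $s_*\ZZ$ at a geometric point $x$ is free on the points $y$ above $x$, so $\theta$ assigns an integer $\theta(y)$ to each of them. We let the correspondence act on geometric points by
\[
x\longmapsto\sum_{s(y)=x}\theta(y)\,[t(y)].
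\]
Integral linear combinations are formed by taking disjoint unions and scaling $\theta$. If $\mathsf T=(Y,s,t,\theta)$ and $\phi$ is an endomorphism of $S$, we put $\phi\mathsf T=(Y,s,\phi\circ t,\theta)$. On cohomology it acts as $\phi^*$ followed by $\mathsf T$.

\begin{lemma}\label{lem:generic}
Let $S$ be a separated scheme of finite type over $\Fp$, and let $U\subset S$ be a dense open subset. If a weighted correspondence over $\Fp$ sends every point of $U(\Fp)$ to zero, then it acts as zero on $H^*(S,\Lambda)$.
\end{lemma}

\begin{proof}
The morphism $(s,t):Y\to S\times S$ is finite. Let $Y'$ be its scheme-theoretic image, with projections $s'$ and $t'$. Then $s'$ is finite. Let $\theta'$ be the composite $s'_*\ZZ\to s_*\ZZ\to\ZZ$. Since $t$ factors through $t'$, the correspondences $(Y,s,t,\theta)$ and $(Y',s',t',\theta')$ have the same action on cohomology.

The integer $\theta'(x,x')$ is the coefficient of $[x']$ in the image of $x$. So $\theta'$ vanishes at all closed points of $U$, and hence on $U$. If $j$ is the inclusion of $U$, then $\ZZ\to j_*j^*\ZZ$ is injective because $U$ is dense. Therefore $\theta'=0$.
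\end{proof}

\subsection{Specialisation of the Hecke operators}

Let $W$ be the strict henselisation of $\ZZ_p=\mathcal O_{L,v}$. By (M3), the higher direct images of $\Lambda$ along $\cX_W\to\mathrm{Spec}\,W$ are constant and commute with base change. So the restriction maps
\begin{equation}\label{eq:base-change}
H^k(X,\Lambda)\longleftarrow H^k(\cX_W,\Lambda)\longrightarrow H^k(\overline X,\Lambda)
\end{equation}
are isomorphisms. The action of $G_L$ is unramified at $v$, and $\Fr_v$ corresponds to $\Phi^*$.

For $x\in\overline X(\Fp)$, a finite subgroup of $\cG_x$ is the product of its connected and reduced parts. Since $\cG_x$ has dimension one, such a subgroup is of the form
\begin{equation}\label{eq:subgroups}
\cG_x[\mathrm F^j]\times D,\qquad D\subset\cG_x(\Fp).
\end{equation}

\begin{lemma}\label{lem:specialise}
For $1\le h\le N$ there is a weighted correspondence $\mathsf T_i$ on $Z_h$ with the following properties.
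\begin{enumerate}
\item The map $H^k(X,\Lambda)\to H^k(Z_h,\Lambda)$ obtained from \eqref{eq:base-change} carries $T_{v,i}$ to $\mathsf T_i$.
\item Let $x\in Z_h(\Fp)$ and let $\tilde x\in\cX(W)$ be a lift. Then
\[
\mathsf T_i(x)=\sum_C\,[x/\overline C],
\]
where $C$ runs over the subgroups of order $p^i$ of $\cG_{\tilde x}[p](\overline\QQ_p)$, and $\overline C$ is the special fibre of the scheme-theoretic closure of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The finite locally free subgroups of $\cG[p]$ of order $p^i$ are classified by a closed subscheme $\cY_i$ of a Grassmannian over $\cX_W$. Its generic fibre is the base change of $Y_i$. By Sec.~\ref{sec:hecke}, the maps $s$ and $t$ extend to $\cY_i$. The map $s$ is proper, and its fibres are finite by \eqref{eq:subgroups}. So $s$ is finite.

Let $j$ be the inclusion of the generic fibre of $\cX_W$. As $\cX_W$ is normal, $j_*\ZZ=\ZZ$. Over the generic fibre $s$ is \'etale and has the usual trace map. We define $\theta$ as the composite
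\[
s_*\ZZ\longrightarrow j_*j^*s_*\ZZ\xrightarrow{\ \mathrm{trace}\ }j_*\ZZ=\ZZ .
\]
This gives a weighted correspondence on $\cX_W$ that induces $T_{v,i}$ on the geometric generic fibre.

The height of the connected part is invariant under isogeny. Hence $t$ maps $s^{-1}(Z_h)_{\mathrm{red}}$ to $Z_h$, and the correspondence restricts to a weighted correspondence $\mathsf T_i$ on $Z_h$. The formation of $s_*\ZZ$ commutes with base change, so the actions are compatible with all the restriction maps. This proves (1).

For (2), let $\xi$ be the geometric generic point of $\tilde x$. The specialisation map $(s_*\ZZ)_x\to(s_*\ZZ)_\xi$ sends a point $y$ above $x$ to the sum of the points above $\xi$ that specialise to $y$. It commutes with $\theta$, and all weights above $\xi$ are $1$. So $\theta(y)$ is the number of subgroups $C$ for which $(x,\overline C)=y$.
\end{proof}

\subsection{The factorisation}

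Let $b=N-k$ with $0\le k\le n$. For $x\in Z_b^\circ(\Fp)$, the group $\cG_x[p](\Fp)$ is a vector space of dimension $k$ over $\FF_p$. For $0\le r\le k$, define an endomorphism $\mathsf S_r$ of the free abelian group on $Z_b^\circ(\Fp)$ by
\[
\mathsf S_r(x)=\sum_{D\subset\cG_x[p](\Fp),\ \dim D=r}[x/D].
\]
By \eqref{eq:transitive} and \eqref{eq:frobenius}, both $\Phi\mathsf S_r(x)$ and $\mathsf S_r\Phi(x)$ equal $\sum_D[x/(\cG_x[\mathrm F]\times D)]$. So $\Phi$ is central in the ring generated by $\Phi$ and the $\mathsf S_r$.

\begin{prop}\label{prop:factor}
On the free abelian group on $Z_b^\circ(\Fp)$ we have
\[
\sum_{i=0}^N(-1)^ip^{i(i-1)/2}\,\mathsf T_i\,z^{N-i}
=P_{v,b}(z,\Phi)\sum_{r=0}^k(-1)^rp^{r(r-1)/2+rb}\,\mathsf S_r\,z^{k-r}.
\]
\end{prop}

\begin{proof}
Let $x\in Z_b^\circ(\Fp)$ and choose a lift $\tilde x\in\cX(W)$, which exists by smoothness. Put $V=\cG_{\tilde x}[p](\overline\QQ_p)$, a vector space of dimension $N$ over $\FF_p$. Reduction maps $V$ onto $\cG_x[p](\Fp)$, and its kernel $V^0$ has dimension $b$.

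Let $C\subset V$ be a subspace. Put $j=\dim(C\cap V^0)$, and let $D$ be the image of $C$ in $V/V^0$, of dimension $r$. The group $\overline C$ has order $p^{j+r}$, and its group of $\Fp$-points is $D$. By \eqref{eq:subgroups} it equals $\cG_x[\mathrm F^j]\times D$. By \eqref{eq:transitive} and \eqref{eq:frobenius},
\[
x/\overline C=\Phi^j(x/D).
\]

We count the subspaces $C$ with given $j$ and $D$. There are $\qb bj$ choices for $C\cap V^0$. Once it is fixed, the possible $C$ form a torsor under the group of linear maps $D\to V^0/(C\cap V^0)$, which has order $p^{r(b-j)}$. Lemma~\ref{lem:specialise} now gives
\[
\mathsf T_i=\sum_{j+r=i}\qb bj\,p^{r(b-j)}\,\Phi^j\mathsf S_r .
\]
For $i=j+r$ we have
\[
\frac{i(i-1)}2+r(b-j)=\frac{j(j-1)}2+\frac{r(r-1)}2+rb .
\]
So the sums over $j$ and over $r$ separate. The sum over $j$ is $P_{v,b}(z,\Phi)$ by \eqref{eq:q-binomial}.
\end{proof}

\section{On Injectivity of Restriction to a Stratum}\label{sec:injectivity}

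It remains to show that restriction to $Z_{N-k}$ loses no cohomology in degree $k$. We first check that the strata stay away from the cusps.

\begin{lemma}\label{lem:proper}
The scheme $Z_2$ is proper over $\Fp$.
\end{lemma}

\begin{proof}
We use the valuative criterion. Take a point of $Z_2$ over the fraction field of a complete discrete valuation ring containing $\Fp$. After a finite extension, the abelian variety $A$ has semistable reduction. Let $T$ be the toric part of its Raynaud extension \cite[IX]{SGA7}. Over the fraction field, $T[p^\infty]$ is a subgroup of $A[p^\infty]$, stable under the endomorphisms.

Suppose that $T\ne0$. Its rational character group is a non-zero vector space over $E$. So $T[p^\infty]$ has a non-zero component at every place of $E$ above $p$. In particular $\cG$ contains $\mu_{p^\infty}$ geometrically. As $\cG$ has dimension one, its connected part then has height $1$, contrary to the definition of $Z_2$.

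Hence $A$ has good reduction. The endomorphisms, the polarisation and the level structure extend, as in \cite[\S5]{Kot}. The resulting point of $\overline X$ lies in the closed subscheme $Z_2$.
\end{proof}

\begin{prop}\label{prop:injective}
For $0\le k\le n$, the restriction map
\[
H^k(\overline X,\Lambda)\longrightarrow H^k(Z_{N-k},\Lambda)
\]
is injective.
\end{prop}

\begin{proof}
It suffices to show that $H^k(Z_h,\Lambda)\to H^k(Z_{h+1},\Lambda)$ is injective for $1\le h<N-k$. Put $\overline X^*=\cX^*\otimes\Fp$.

First let $h\ge2$. By Lemma~\ref{lem:proper}, $Z_h$ is closed in $\overline X^*$, so $\omega$ is ample on it by (M2). By Prop.~\ref{prop:strata}, $Z_h^\circ$ is the non-vanishing locus of a section of an ample line bundle. It is therefore affine, and it is smooth of pure dimension $N-h>k$. Artin's vanishing theorem \cite[XIV]{SGA4} and Poincar\'e duality give $H^k_c(Z_h^\circ,\Lambda)=0$. The required injectivity follows from the exact sequence
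\[
H^k_c(Z_h^\circ,\Lambda)\to H^k(Z_h,\Lambda)\to H^k(Z_{h+1},\Lambda).
\]

Now let $h=1$, so that $k<n$. The variety $\overline X^*$ is normal of pure dimension $n\ge2$, and its boundary is finite. So a positive power of $a_1$ extends to a section of an ample line bundle on $\overline X^*$. Every component of its zero locus has dimension at least $n-1\ge1$, and therefore meets $\overline X$. Thus the zero locus is the closure of $Z_2$, which is $Z_2$ itself by Lemma~\ref{lem:proper}. It follows that $U=\overline X^*\setminus Z_2$ is affine.

Let $j:\overline X\to\overline X^*$ be the inclusion. Since $Z_2\subset\overline X$, the complex $Rj_*\Lambda$ gives an exact sequence
\[
H^k_c(U,Rj_*\Lambda)\to H^k(\overline X,\Lambda)\to H^k(Z_2,\Lambda).
\]
By Verdier duality, the first group is dual to $H^{2n-k}(U,j_!\Lambda(n))$. This vanishes by Artin's theorem, because $U$ is affine of dimension $n<2n-k$.
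\end{proof}

\end{document}
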